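\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=17cm,textheight=22cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Le}{\mathrm{Le}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{High activation energy limit for near-equidiffusional flames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thermo-diffusive system of premixed combustion with activation energy $1/\vep$ and Lewis number $1+\ell\vep$. We prove that its solutions converge to those of the free boundary problem derived formally by Matkowsky and Sivashinsky in 1979, for as long as the latter remain classical. This holds in every dimension and for every $\ell\in\RR$. For well-prepared data we obtain the optimal rate $O(\vep)$, and uniform $C^{1,\alpha}$ bounds for the level sets in the reaction zone.

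The system has no comparison principle. Our main tool is an improvement of oscillation modelled on the one found by Audrito and Serra for semilinear one-phase problems.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the thermo-diffusive system
\begin{equation}\label{eq:system}
\partial_t\Theta_\vep=\Le\,\Delta\Theta_\vep+\omega_\vep,\qquad
\partial_tY_\vep=\Delta Y_\vep-\omega_\vep,\qquad
\omega_\vep:=\frac{Y_\vep}{2\vep^2}\,f_\vep\Big(\frac{\Theta_\vep-1}{\vep}\Big)
\end{equation}
in $\RR^N$, $N\ge1$. Here $\Theta_\vep$ is the temperature, $Y_\vep\ge0$ is the mass fraction of the reactant, and $1/\vep$ is the reduced activation energy. The Lewis number is
\[
\Le=1+\ell\vep\qquad\text{for some fixed }\ell\in\RR .
\]
The functions $f_\vep$ are smooth and satisfy, for some constant $\Lambda$,
\begin{equation}\label{eq:f}
0\le f_\vep(s)\le e^s,\qquad e^s-f_\vep(s)\le\Lambda\vep\,(e^{s/2}+e^{2s})\qquad\text{for all }s\in\RR .
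\end{equation}
This covers $f_\vep(s)=e^s$ and the Arrhenius law $f_\vep(s)=\exp\big(s/(1+q\vep s)\big)$ with $q\in(0,1)$, extended by zero for $1+q\vep s\le0$. It also allows a cut-off below a fixed ignition temperature smaller than $1$.

\subsection*{Connection to a free boundary problem}
In terms of the reduced enthalpy $S_\vep:=(\Theta_\vep+Y_\vep-1)/\vep$, the system reads
\begin{equation}\label{eq:YS}
\Delta Y_\vep-\partial_tY_\vep=\frac{Y_\vep}{2\vep^2}\,f_\vep\Big(S_\vep-\frac{Y_\vep}{\vep}\Big),\qquad
\partial_tS_\vep=\Le\,\Delta S_\vep-\ell\,\Delta Y_\vep .
\end{equation}
Matched asymptotic expansions predict that the reaction concentrates on a moving front as $\vep\downarrow0$, and that the limit solves
\begin{equation}\label{eq:NEF}
\partial_tY=\Delta Y\ \text{ in }\{Y>0\},\qquad
|\nabla Y|^2=e^{S}\ \text{ on }\partial\{Y>0\},\qquad
\partial_tS=\Delta S-\ell\,\Delta Y .
\end{equation}
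The last equation holds across the front in the sense of distributions, so it contains the jump condition $[\partial_\nu S]=\ell[\partial_\nu Y]$.

Problem \eqref{eq:NEF} is the \emph{near-equidiffusional flame model} of Matkowsky and Sivashinsky \cite{MS}; see also \cite{BuL}. It is the standard setting for cellular and pulsating instabilities of flames, and it leads formally to the Kuramoto--Sivashinsky equation \cite{Si}. These phenomena require $\ell\neq0$. For the analysis of \eqref{eq:NEF} near planar fronts we refer to \cite{BrL,Lo}.

\subsection*{Justifying the limit}
The derivation in \cite{MS} is formal, which raises the following question.

\begin{prob}\label{prob}
Do solutions of \eqref{eq:YS} converge to solutions of \eqref{eq:NEF} when $\ell\ne0$?
\end{prob}

When $\ell=0$ the enthalpy solves the heat equation, and \eqref{eq:YS} reduces to a scalar equation. Its limit was studied by Berestycki, Caffarelli and Nirenberg \cite{BCN} for travelling waves. The evolution problem was treated by Caffarelli and V\'azquez \cite{CV}, and then in \cite{CLW,LVW,Kim,We,AW}. Fern\'andez Bonder and Wolanski \cite{FW} allowed a non-constant enthalpy, still with $\Le=1$. This is the closest earlier work.

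For $\Le\neq1$, the rigorous results that we know of concern special solutions: planar waves \cite{BNS}, travelling waves in a strip \cite{DM}, and slowly evolving spherical flames \cite{LRW}. To our knowledge Problem \ref{prob} has remained open for general time-dependent flames. The obstacle is that \eqref{eq:system} has no comparison principle and no longer reduces to one equation.

\subsection*{Classical solutions and prepared data}
We write $z^\pm=\max\{\pm z,0\}$.

\begin{defn}\label{def:classical}
A \emph{classical solution} of \eqref{eq:NEF} on $[0,T]$, with constant $M\ge1$, is a pair $(\psi,S)$ of uniformly continuous functions on $\RR^N\times[0,T]$ such that
\[
|\psi|,\ |\nabla\psi|,\ |D^2\psi|,\ |\partial_t\psi|,\ |S|,\ |\nabla S|\le M,\qquad |\psi|+|\nabla\psi|\ge 1/M,
\]
and such that $Y:=\psi^+$ and $S$ solve \eqref{eq:NEF}. Its \emph{front} is $\Gamma:=\{\psi=0\}$, with time slices $\Gamma_t$. The free boundary condition means that $|\nabla\psi|^2=e^S$ on $\Gamma$.
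\end{defn}

Thus $\psi$ is just an extension of $Y$ to the burnt side. The expected inner profile of the flame is the solution $g$ of
\begin{equation}\label{eq:g}
g'=\sqrt{B(g)},\quad g(0)=1,\qquad\text{where}\quad B(s):=\int_0^s\beta,\quad\beta(s):=se^{-s}.
\end{equation}
It solves $g''=\frac12\beta(g)$. We set $U(z):=\vep g(z/\vep)$.

\begin{defn}\label{def:prepared}
Let $\delta\ge\vep$. Initial data for \eqref{eq:YS} are \emph{$\delta$-prepared} if, at $t=0$, the function $Y_\vep$ is nonnegative and $M$-Lipschitz, $S_\vep$ is uniformly continuous, and
\[
U(\psi-\delta)-\vep^2\le Y_\vep\le U(\psi+\delta)+\vep^2,\qquad |S_\vep-S|\le\delta .
\]
\end{defn}

\subsection*{New results}
A constant is called \emph{universal} if it depends only on $N$, $\ell$, $\Lambda$ and $M$. Our main result is the following error estimate. It assumes neither that $\ell$ is small nor that the limit flame is stable or symmetric.

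\begin{thm}\label{thm:main}
There are universal constants $C,K,c>0$ with the following property. Let $(\psi,S)$ be a classical solution of \eqref{eq:NEF} on $[0,T]$, and let $0<\vep\le\delta\le ce^{-KT}$. Then the solution of \eqref{eq:YS} with $\delta$-prepared data exists on $[0,T]$, and
\[
\|Y_\vep(\cdot,t)-Y(\cdot,t)\|_{L^\infty(\RR^N)}+\|S_\vep(\cdot,t)-S(\cdot,t)\|_{L^\infty(\RR^N)}\le C\delta e^{Kt}\qquad\text{for all }t\in[0,T].
\]
\end{thm}

The second result justifies the leading term of the inner expansion.

\begin{thm}\label{thm:zone}
In Theorem \ref{thm:main} let $\delta=\vep$, and fix $t_1\in(0,T)$ and $R,\vartheta>0$. There are a universal $\alpha\in(0,1)$ and a constant $C$ independent of $\vep$ such that the following holds for small $\vep$ and all $t\in[t_1,T]$.

\smallskip
\noindent(i) For every $x_0\in\Gamma_t$ there is $b\in[-C,C]$ such that, as functions of $y$,
\[
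\big\|\vep^{-1}Y_\vep(x_0+\vep y,t)-g\big(\nabla\psi(x_0,t)\cdot y+b\big)\big\|_{C^{1,1/2}(B_R)}\le C\vep^\alpha .
\]

\noindent(ii) The set $\{Y_\vep(\cdot,t)=\vartheta\vep\}$ is a normal graph over $\Gamma_t$ of height at most $C\vep$. Its unit normal has $C^\alpha$ norm at most $C$, and differs from that of $\Gamma_t$ by at most $C\vep^\alpha$.
\end{thm}

By (i), $Y_\vep$ is comparable to $\vep$ on $\Gamma_t$, where $Y$ vanishes. Hence the rate $O(\vep)$ given by Theorem \ref{thm:main} for $\delta=\vep$ is optimal. We are not aware of an earlier estimate of this order even for $\ell=0$.

Classical solutions exist for all regular data that satisfy the two conditions at the front.

\begin{prop}\label{prop:exist}
Let $\alpha\in(0,1)$ and $\psi_0\in C^{2,\alpha}(\RR^N)$, with $\inf(|\psi_0|+|\nabla\psi_0|)>0$. Assume that $S_0-\ell\psi_0^+\in C^{1,\alpha}(\RR^N)$ and that $|\nabla\psi_0|^2=e^{S_0}$ on $\{\psi_0=0\}$. Then \eqref{eq:NEF} has a classical solution with data $(\psi_0,S_0)$ on some interval $[0,T]$, $T>0$.
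\end{prop}

Together these results answer Problem \ref{prob} up to the first singularity of the limit flame.

\begin{cor}\label{cor:main}
Let $\psi_0,S_0$ be as in Proposition \ref{prop:exist}, and let $[0,T]$ be any interval on which a classical solution with these data exists. Solve \eqref{eq:YS} with data $(\psi_0^+,S_0)$. Then $(Y_\vep,S_\vep)\to(Y,S)$ uniformly in $\RR^N\times[0,T]$, with error $O(\vep|\log\vep|)$. For the data $(U(\psi_0),S_0)$ the error is $O(\vep)$. In both cases $\omega_\vep\to e^{S/2}\,\mathcal H^{N-1}|_{\Gamma_t}\rd t$ in the sense of distributions.
\end{cor}

We make no claim beyond the first singular time, nor for a fixed Lewis number different from $1$.

\section{Outline of the proofs and plan of the paper}\label{sec:outline}

From now on we write
\[
H:=\Delta-\partial_t,\qquad u:=Y_\vep,\qquad v:=u-Y,\qquad\sigma:=S_\vep-S,
\]
and $Q_r(x,t):=\overline{B_r}(x)\times[t-r^2,t]$. Unless stated otherwise, the constants $C$, $c$ and those in $O(\cdot)$ are universal.

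The proof of Theorem \ref{thm:main} is a continuity argument with a large parameter $A\ge A_0$. Set
\[
E(t):=\delta e^{Kt},\qquad K:=K_0A^2,\qquad\rho(t):=\min\big\{\sqrt{t/2},\,1/A\big\},
\]
where the universal constants $A_0,K_0\ge1$ will be fixed in Lemma \ref{lem:trap}. We consider a solution with $\delta$-prepared data on an interval $[0,T_1]\subset[0,T]$, and assume that
\begin{equation}\label{eq:HA}
\|\sigma(\cdot,t)\|_\infty\le AE(t)\quad\text{for }t\le T_1,\qquad E(T_1)\le e_A.
\end{equation}
Here $e_A>0$ is small, depending on $A$ and on universal constants. In particular $\vep\le e_A$ is small, $|\sigma|\le1$, and $\Le\in[\frac12,\frac32]$. Universal constants never depend on $A$.

The main step says that near the front $u$ is a shifted profile, and that the shift oscillates much less than its size.

\begin{thm}\label{thm:osc}
There is a universal $\gamma\in(0,\frac12]$ with the following property. Assume \eqref{eq:HA}. Let $X_0=(x_0,t_0)\in\Gamma$ with $0<t_0\le T_1$, and write $E=E(t_0)$ and $\rho=\rho(t_0)$. Then for every $r\in(0,\rho]$ there is a number $a$ with $|a|\le CE$ such that
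\[
|u-U(\psi+a)|\le CE\Big[\Big(\frac r\rho\Big)^\gamma+\frac Er\Big]\qquad\text{in }Q_r(X_0).
\]
\end{thm}

It allows us to improve \eqref{eq:HA}.

\begin{prop}\label{prop:enthalpy}
If \eqref{eq:HA} holds, then $\|\sigma(\cdot,t)\|_\infty\le C_*E(t)$ for $t\le T_1$, with $C_*$ universal.
\end{prop}

Let us explain, informally, why Theorem \ref{thm:osc} is needed. If $S_\vep$ is regarded as given, the equation for $u$ has a comparison principle, and $\sigma$ acts as a Neumann datum for $v$. This suggests the bound $\|v(t)\|_\infty\lesssim\delta+\int_0^t(t-s)^{-1/2}\|\sigma(s)\|_\infty\rd s$. In turn, $\sigma$ is essentially the singular integral $\ell H^{-1}\Delta v$, which is bounded only by $\|v\|_\infty\big|\log\|v\|_\infty\big|$. With the kernel $(t-s)^{-1/2}$ this logarithm is fatal: the resulting inequality admits solutions of the form $e^{-c/t}$ even when $\delta=0$.

A H\"older bound for $v$ of the same size as $\|v\|_\infty$ would remove the logarithm. Such a bound is false, because $v$ nearly jumps across the front. However, the kernel of $H^{-1}\Delta$ has a cancellation in time, so it is enough to control the time increments of $v$ outside a thin strip. Theorem \ref{thm:osc} gives this control, with an error that is summable over the dyadic scales between $E$ and $\rho$. Tangential regularity removes a logarithm in a similar way in the theory of vortex patches \cite{BC}.

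The idea behind Theorem \ref{thm:osc} is due to Audrito and Serra \cite[Remark 3.2 and Lemma 6.3]{AS}, who built on De Silva \cite{DS} and Savin \cite{Sa} to treat a scalar elliptic equation. They trap the solution between shifts of two truncated one-dimensional profiles with slopes $1\pm\vep$. They then show that the gap between the shifts contracts from one scale to the next, until the thickness of the layer interferes. We use this scheme with three changes: the equation is parabolic, the reference hyperplane is replaced by the moving front, and the profiles solve perturbed ODEs that absorb the variation of $S$ across the layer. The last change is what gives the optimal rate. For parabolic versions of De Silva's method with sharp free boundaries, see \cite{DFS,CMST}.

Section \ref{sec:ode} constructs the barriers, and Section \ref{sec:lip} contains the global estimates for $u$. Theorem \ref{thm:osc} is proved in Section \ref{sec:osc}, and Proposition \ref{prop:enthalpy} in Section \ref{sec:enth}. Sections \ref{sec:exist} and \ref{sec:main} prove the results of the introduction.

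\section{One-dimensional profiles and barriers}\label{sec:ode}

On $[0,1]$ the function $B(s)$ is comparable to $s^2$, and $(\sqrt B)'\ge c$. It follows from \eqref{eq:g} that $g$ is increasing, convex and $1$-Lipschitz, and that
\begin{equation}\label{eq:gtails}
g(z)+g'(z)\le Ce^{cz}\quad\text{for }z\le0,\qquad g'(z)\ge c,\quad 1-g'(z)\le Ce^{-cz}\quad\text{for }z\ge0 .
\end{equation}
In particular $|U(z)-z^+|\le C\vep$. The inverse of $g$ is $G(s):=\int_1^sB^{-1/2}$.

For small $\kappa>0$ we define
\[
p_\pm(s):=B(s)\mp\kappa(1-e^{-s/4}),\qquad G_\pm(s):=\int_1^sp_\pm^{-1/2}\quad\text{for }s\ge m_\pm,
\]
where $m_\pm\ge0$ is the largest zero of $p_\pm$. Thus $m_-=0$. Let $g_\pm$ be the inverse of $G_\pm$, extended by the constant $m_\pm$ to the left of $G_\pm(m_\pm)$.

\begin{lem}[Truncated profiles]\label{lem:profiles}
If $\kappa$ is smaller than an absolute constant, the following statements hold with absolute constants.

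\smallskip
\noindent(i) $g_\pm\in C^{1,1}(\RR)$ and $0\le g_\pm'\le2$. Moreover $g_\pm$ is constant on $(-\infty,-C\kappa^{-1/2}]$, while $g_\pm'(z)\ge c$ and $|g_\pm''(z)|\le Ce^{-cz}$ for $z\ge0$.

\smallskip
\noindent(ii) $\beta(s)|G_\pm(s)|\le Ce^{-s/4}$ for $s\ge m_\pm$.

\smallskip
\noindent(iii) $|g_\pm(z)-g(z)|\le C\kappa(1+z^+)$ for $z\in\RR$.

\smallskip
\noindent(iv) If $\kappa\ge5\vep$, $z\in\RR$ and $z_*:=C(1+\kappa z^+)$, then
\[
g_-(z-z_*)\le(g(z)-\vep)^+,\qquad g(z)+\vep\le g_+(z+z_*).
\]
\end{lem}

\begin{proof}
\emph{Step 1.} The quotient $B(s)/(1-e^{-s/4})$ is smooth on $[0,\infty)$. It vanishes at $0$ with derivative $2$, is positive elsewhere, and tends to $1$. Therefore $m_+=\kappa/2+O(\kappa^2)$ and
\[
p_\pm(s)\ge cs(s-m_\pm)\ \text{ on }[m_\pm,1],\qquad p_-(s)\ge c\kappa s\ \text{ on }[0,1],\qquad p_\pm\ge c\ \text{ on }[1,\infty).
\]
Integrating, we get $|G_\pm(s)|\le C\min\{s^{-1/2},\kappa^{-1/2}\}$ on $[m_\pm,1]$ and $G_\pm(s)\le Cs$ on $[1,\infty)$. This gives (ii). It also gives (i), because $g_\pm'=\sqrt{p_\pm(g_\pm)}$ in $\RR$ and $g_\pm''=\frac12p_\pm'(g_\pm)$ where $g_\pm>m_\pm$.

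\smallskip
\emph{Step 2.} We have $|\sqrt{p_\pm}-\sqrt B|\le\kappa(1-e^{-s/4})/\sqrt B\le C\kappa$ on $[m_\pm,\infty)$. So for $z\le0$ the difference $y:=g_\pm-g$ solves $y'=q(z)y+O(\kappa)$, with $q\ge c$ and $y(0)=0$. Integrating backwards gives $|y|\le C\kappa$. Next,
\begin{equation}\label{eq:GG}
G_+\le G\ \text{ on }[m_+,1],\qquad G_-\ge G\ \text{ on }(0,1],\qquad|G_\pm-G|\le C\kappa s\ \text{ on }[1,\infty).
\end{equation}
For $z\ge0$ put $s=g_\pm(z)\le1+2z$. Then $|g_\pm(z)-g(z)|=|g(G(s))-g(G_\pm(s))|\le C\kappa s$, and (iii) follows.

\smallskip
\emph{Step 3.} Let $s=g(z)+\vep$. If $s\le m_+$, the second inequality in (iv) is trivial. Otherwise $s\ge2\vep$, so that $G(s)-G(s-\vep)\le\vep/\sqrt{B(\vep)}\le C$. By \eqref{eq:GG} we get $G_+(s)\le z+C+C\kappa s$, which is the desired inequality.

Now let $s=(g(z)-\vep)^+$, so that $z\le G(s+\vep)$. Since $p_-$ is increasing, $G_-(s+\vep)-G_-(s)\le\int_0^\vep p_-^{-1/2}\le C$. By \eqref{eq:GG} we get $G_-(s)\ge z-C-C\kappa s$, which is the first inequality.
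\end{proof}

We will compose these profiles with modifications of $\psi$. Barriers of this general kind go back to \cite{BCN,LVW}. We first record some consequences of Definition \ref{def:classical}. By interpolation, $\nabla\psi$ is Lipschitz for the parabolic distance. Following gradient lines, we also see that
\begin{equation}\label{eq:dist}
|\nabla\psi|\ge\frac1{2M}\quad\text{and}\quad\dist(x,\Gamma_t)\le2M|\psi(x,t)|\qquad\text{where }|\psi|\le\frac1{2M}.
\end{equation}
Set
\[
\mu:=3(N+1)M^3,\qquad\lambda:=\frac1{4\mu},\qquad\mathcal N:=\{|\psi|<\lambda\},\qquad\Psi_\pm:=\psi\mp\mu\min\{\psi^-,\lambda\}^2 .
\]
Then $|\Psi_\pm-\psi|\le\psi^-/4$ everywhere. In $\mathcal N$ we have $\nabla\Psi_\pm=(1\pm2\mu\psi^-)\nabla\psi$, with a factor in $[\frac12,\frac32]$. In $\mathcal N\cap\{\psi<0\}$ we have $H\Psi_\pm=(1\pm2\mu\psi^-)H\psi\mp2\mu|\nabla\psi|^2$. The choice of $\mu$, the free boundary condition and \eqref{eq:dist} then give
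\begin{equation}\label{eq:Psi}
\pm H\Psi_\pm\le0\quad\text{and}\quad\big||\nabla\Psi_\pm|^2-e^S\big|\le C|\Psi_\pm|\qquad\text{a.e. in }\mathcal N .
\end{equation}

We regard the first equation in \eqref{eq:YS} as the scalar equation
\begin{equation}\label{eq:scalar}
Hu=F(x,t,u),\qquad F(x,t,u):=\frac u{2\vep^2}f_\vep\Big(S_\vep(x,t)-\frac u\vep\Big).
\end{equation}
As long as $|\sigma|\le1$, assumption \eqref{eq:f} yields, for $s\ge0$,
\begin{equation}\label{eq:F}
0\le F(x,t,\vep s)\le\frac C\vep e^{-s/2},\qquad 2\vep F(x,t,\vep s)=\beta(s)e^{S_\vep}+O(\vep e^{-s/4}).
\end{equation}
For fixed $\vep$, $F$ is locally Lipschitz in $u$, uniformly in $(x,t)$. So $u$ can be compared with bounded sub- and supersolutions of \eqref{eq:scalar} of class $W^{2,1}_{\infty}$, both in cylinders and in $\RR^N\times[0,T_1]$.

\begin{lem}[Barriers]\label{lem:barrier}
There are universal constants $C_0\ge5$ and $C_1$ such that the following holds for small $\vep$, with $\kappa:=C_0\vep$ and $U_\pm(z):=\vep g_\pm(z/\vep)$. Fix a sign. Suppose that $\phi\in W^{2,1}_\infty$ and that, a.e.\ in an open subset of $\mathcal N$, we have $|\sigma|\le1$, $|\nabla\phi|\le1/(8M)$, and
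\begin{equation}\label{eq:barrier}
\pm H\phi\le0,\qquad\pm\big(|\nabla\Psi_\pm+\nabla\phi|^2-|\nabla\Psi_\pm|^2\big)\le-C_1(|\sigma|+|\phi|).
\end{equation}
Then $W:=U_\pm(\Psi_\pm+\phi)$ satisfies $\pm\big(HW-F(\cdot,W)\big)\le0$ a.e.\ in that set.
\end{lem}

\begin{proof}
On $\{W=\vep m_\pm\}$ we have $HW=0$ a.e. The claim holds there because $F\ge0$ and $F(\cdot,0)=0$.

Elsewhere put $\zeta:=\Psi_\pm+\phi$ and $s:=W/\vep$, so that $\zeta=\vep G_\pm(s)$ and
\[
2\vep HW=\Big(\beta(s)\mp\frac\kappa4e^{-s/4}\Big)|\nabla\zeta|^2+2\vep\sqrt{p_\pm(s)}\,H\zeta .
\]
By \eqref{eq:Psi},
\[
e^{S_\vep}=|\nabla\Psi_\pm|^2+O\big(|\sigma|+|\phi|+\vep|G_\pm(s)|\big).
\]
Using \eqref{eq:F} and Lemma \ref{lem:profiles}(ii), we find
\[
\begin{split}
2\vep\big(HW-F(\cdot,W)\big)={}&\beta(s)\Big[|\nabla\zeta|^2-|\nabla\Psi_\pm|^2+O(|\sigma|+|\phi|)\Big]\\
&+e^{-s/4}\Big[\mp\frac\kappa4|\nabla\zeta|^2+O(\vep)\Big]+2\vep\sqrt{p_\pm(s)}\,H\zeta,
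\end{split}
\]
with constants independent of $\kappa$. The first term has the required sign if $C_1$ is large. So does the second if $C_0$ is large, because $|\nabla\zeta|\ge1/(8M)$. So does the third, by \eqref{eq:Psi} and \eqref{eq:barrier}.
\end{proof}

From now on $\kappa=C_0\vep$. The barriers are close to the exact profile: if $\vep\le E\le1$ and $|a|\le CE$, then
\begin{equation}\label{eq:close}
|U_\pm(\Psi_\pm+a)-U(\psi+a)|\le C(E^2+\vep\psi^+).
\end{equation}
Indeed, $|U_\pm(z)-U(z)|\le C\vep(\vep+z^+)$ by Lemma \ref{lem:profiles}(iii). Also, $\Psi_\pm$ differs from $\psi$ only where $\psi<0$. There, by convexity,
\[
|U(\Psi_\pm+a)-U(\psi+a)|\le\mu\psi^2\,U'(\psi/2+a).
\]
This is at most $CE^2$ if $|\psi|\le4|a|$, and at most $C\psi^2e^{-c|\psi|/\vep}\le C\vep^2$ otherwise.

\section{Lipschitz and trapping estimates}\label{sec:lip}

Uniform gradient bounds are classical for compactly supported reaction terms \cite{CV,CLW}. We need a version that allows exponential tails and uses no derivative of $S_\vep$. We obtain it by the two-point method of Ishii and Lions \cite{IL}.

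\begin{lem}[Lipschitz estimate]\label{lem:lip}
If \eqref{eq:HA} holds, then $|\nabla u|\le C$ in $\RR^N\times[0,T_1]$.
\end{lem}

\begin{proof}
Replace $u$ by $\vep^{-1}u(\vep x,\vep^2t)$. Then $u$ is bounded and nonnegative, and \eqref{eq:F} gives $0\le Hu\le\Lambda'e^{-u/2}$ with $\Lambda'$ universal. Let $z:=J(u)$, where $1/J'(u)=1-\frac12e^{-u/2}$. Then $1\le J'\le2$ and
\begin{equation}\label{eq:z}
Hz=J'(u)Hu-\tfrac14e^{-u/2}|\nabla z|^2 .
\end{equation}
Put $\varpi(r):=Lr+1-e^{-Lr}$, with $L\ge2M$, so that $L\le\varpi'\le2L$. It suffices to prove $z(x,t)-z(y,t)\le\varpi(|x-y|)$ for a universal $L$. This holds at $t=0$.

Suppose that it fails later. Then, for all small $\eta>0$, the function
\[
z(x,t)-z(y,t)-\varpi(|x-y|)-\eta\sqrt{1+|x|^2}
\]
has a positive maximum at a point with $t>0$ and $r:=|x-y|>0$. There
\[
|\nabla z(y,t)|=\varpi'(r),\qquad|\nabla z(x,t)|\le\varpi'(r)+\eta,\qquad u(x,t)-u(y,t)\ge Lr/2 .
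\]
Let $e=(x-y)/r$. Differentiate twice along $(e,-e)$ and along $(e',e')$ for $e'\perp e$, and once in time. This gives
\[
Hz(x,t)-Hz(y,t)\le4\varpi''(r)+N\eta=-4L^2e^{-Lr}+N\eta .
\]
Inserting \eqref{eq:z} and using $e^{-u/2}\le1$, we arrive at
\[
e^{-u(y,t)/2}\Big[L^2\Big(4e^{-Lr}+\tfrac14\big(1-e^{-Lr/4}\big)\Big)-2\Lambda'\Big]\le C(L)\,\eta .
\]
The bracket is at least $cL^2-2\Lambda'\ge1$ for a universal $L$. Since $u$ is bounded, this is impossible for small $\eta$.
\end{proof}

\begin{lem}[Global trapping]\label{lem:trap}
The constants $A_0$, $K_0$ and $e_A$ can be chosen so that \eqref{eq:HA} implies
\begin{equation}\label{eq:trap}
U_-\big(\Psi_--3C_2E(t)\big)\le u\le U_+\big(\Psi_++3C_2E(t)\big)\qquad\text{in }\RR^N\times[0,T_1],
\end{equation}
with $C_2$ universal. In particular, $\|v(\cdot,t)\|_\infty\le CE(t)$.
\end{lem}

\begin{proof}
\emph{Step 1: Initial time.} By Definition \ref{def:prepared} and Lemma \ref{lem:profiles}(iv), we have $U_-(\psi-C\delta)\le u\le U_+(\psi+C\delta)$ at $t=0$. The functions $U_\pm$ are constant on $(-\infty,-C\sqrt\vep]$. So, for a large universal $C'$, replacing $\psi$ by $\Psi_\pm$ changes nothing on $\{\psi\le-C'\sqrt\delta\}$. Elsewhere $|\Psi_\pm-\psi|\le C\delta$. Hence there is a universal $C_2\ge\max\{1,16M^2C_1\}$ such that
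\[
U_-(\Psi_--C_2\delta)\le u\le U_+(\Psi_++C_2\delta)\qquad\text{at }t=0 .
\]

\emph{Step 2: Barriers.} Fix a smooth $\chi:\RR\to[-1,1]$ with bounded derivatives and $\chi(z)=z$ for $|z|\le\frac12$. Let $A_0:=\max\{3C_2,1/\lambda\}$ and
\[
\phi:=\pm C_2E(t)\big(2-\chi(A\psi)\big),\qquad W_\pm:=U_\pm(\Psi_\pm+\phi).
\]
For a universal $K_0$ we have $\pm H\phi\le C_2E\,(CA^2-K)\le-E$ a.e. We check that $\pm(HW_\pm-F(\cdot,W_\pm))\le0$ in three regions, taking $e_A$ small.

In $\{|\psi|<1/(2A)\}\subset\mathcal N$, the gradient $\nabla\phi=\mp C_2AE\,\nabla\psi$ is small. Therefore
\[
\pm\big(|\nabla\Psi_\pm+\nabla\phi|^2-|\nabla\Psi_\pm|^2\big)\le-\tfrac12C_2AE\,|\nabla\psi|^2\le-2C_1AE\le-C_1(|\sigma|+|\phi|),
\]
and Lemma \ref{lem:barrier} applies.

In $\{\psi\le-1/(2A)\}$ we have $\Psi_\pm+\phi\le-1/(4A)$. So $W_\pm=\vep m_\pm$ near this set, and the inequality is clear.

In $\{\psi\ge1/(2A)\}$ we have $H\psi=0$ and $\psi+\phi\ge1/(4A)$. By Lemma \ref{lem:profiles}(i) and \eqref{eq:F},
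\[
\pm\big(HW_\pm-F(\cdot,W_\pm)\big)\le-cE+C\vep^{-1}e^{-c/(A\vep)}\le0 .
\]

The comparison principle gives $W_-\le u\le W_+$, hence \eqref{eq:trap}. The bound on $v$ follows from \eqref{eq:close} and $|U(z)-z^+|\le C\vep$.
\end{proof}

\section{Improvement of oscillation}\label{sec:osc}

In this section we prove Theorem \ref{thm:osc}. We assume \eqref{eq:HA} and keep $X_0$, $E$ and $\rho$ as in its statement.

\begin{defn}
We say that $u$ satisfies ${\rm Trap}(a,b,r)$ if $-3C_2E\le a\le b\le3C_2E$ and
\[
U_-(\Psi_-+a)\le u\le U_+(\Psi_++b)\qquad\text{in }Q_r(X_0).
\]
\end{defn}

\begin{lem}\label{lem:harnack}
There are universal constants $\theta,c_0\in(0,1)$ and $L\ge1$ with the following property. Suppose that $u$ satisfies ${\rm Trap}(a,b,r)$ with $r\le\rho$, and that
\begin{equation}\label{eq:gap}
d:=b-a\ge L\Big(AEr+\frac{E^2}r\Big).
\end{equation}
Then $u$ satisfies ${\rm Trap}(a',b',\theta r)$ for some $a',b'$ with $b'-a'\le(1-c_0)d$.
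\end{lem}

\begin{proof}
The constants $c$ and $C$ below do not depend on $L$, which is chosen last. Since $d\le6C_2E$, assumption \eqref{eq:gap} implies
\begin{equation}\label{eq:small}
r+\frac Er+\frac dr\le\frac CL .
\end{equation}
In particular $Q_r(X_0)\subset\mathcal N$. We use the coordinates $y=(x-x_0)/r$ and $\tau=(t-t_0)/r^2$, rotated so that $\nabla\psi(X_0)=qe_N$ with $q\in[1/M,M]$. In $Q_r(X_0)$ we have
\begin{equation}\label{eq:taylor}
\psi=qry_N+O(r^2),\qquad\nabla\Psi_\pm=qe_N+O(r).
\end{equation}
Set $k:=1/(8N)$ and $\theta:=k/8$.

\smallskip
\emph{Step 1: A gain on the unburnt side.} Consider the nonnegative functions
\[
v_-:=u-U_-(\psi+a),\qquad v_+:=U_+(\psi+b)-u\qquad\text{in }D:=Q_r(X_0)\cap\{y_N>k/2\}.
\]
In $D$ we have $\psi\ge cr$ and $\psi+a\ge cr$, by \eqref{eq:small} and \eqref{eq:taylor}. Hence $u\ge cr$ there. By \eqref{eq:F} and Lemma \ref{lem:profiles}(i),
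\[
r^2|Hv_\pm|\le Cr^2\vep^{-1}e^{-cr/\vep}\le C\vep^2/r\le Cd/L\qquad\text{in }D .
\]
By \eqref{eq:close} and \eqref{eq:gtails}, we also have $v_++v_-\ge cd-C(E^2+\vep r)\ge cd/2$ in $D$.

So one of $v_\pm$ is at least $cd/4$ at $(y,\tau)=(e_N/2,-1/2)$. For large $L$, the interior parabolic Harnack inequality shows that the same function is at least $2c_1d$ on
\[
\Sigma:=\{|y'|\le\tfrac12,\ y_N=k,\ -\tfrac14\le\tau\le0\},
\]
where $c_1\in(0,1)$ is universal and independent of $L$. Since $U_\pm$ are $2$-Lipschitz, one of the following holds:
\[
\text{(a)}\quad u\ge U_-(\Psi_-+a+c_1d)\ \text{ on }\Sigma,\qquad\qquad
\text{(b)}\quad u\le U_+(\Psi_++b-c_1d)\ \text{ on }\Sigma .
\]

\emph{Step 2: Crossing the reaction zone.} Let
\[
\mathcal B:=\{|y'|<\tfrac12,\ |y_N|<k,\ -\tfrac14<\tau\le0\},\qquad
\pi(y,\tau):=\tfrac k2+y_N+Ny_N^2-|y'|^2+\tau .
\]
In $\mathcal B$ we have $(\Delta_y-\partial_\tau)\pi=1$, $\partial_{y_N}\pi\ge\frac34$ and $|\pi|\le1$. Moreover $\pi\le0$ on the parabolic boundary of $\mathcal B$ outside $\Sigma$, and $\pi\ge k/4$ in $Q_{\theta r}(X_0)\subset\mathcal B$.

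In case (a) take the sign $-$ and $\phi:=a+c_1d\,\pi$. In case (b) take the sign $+$ and $\phi:=b-c_1d\,\pi$. By Step 1 and ${\rm Trap}(a,b,r)$,
\begin{equation}\label{eq:order}
\pm\big(U_\pm(\Psi_\pm+\phi)-u\big)\ge0
\end{equation}
on the parabolic boundary of $\mathcal B$. Inside $\mathcal B$ we have $\pm H\phi=-c_1d/r^2<0$, $|\nabla\phi|\le C/L$ and $|\sigma|+|\phi|\le CAE$. By \eqref{eq:taylor}, \eqref{eq:small} and \eqref{eq:gap},
\[
\pm\big(|\nabla\Psi_\pm+\nabla\phi|^2-|\nabla\Psi_\pm|^2\big)\le-\frac{c_1d}r\Big(\frac{3q}2-Cr-C\frac dr\Big)\le-c\,\frac dr\le-cLAE .
\]
For large $L$ the hypotheses of Lemma \ref{lem:barrier} hold. By comparison, \eqref{eq:order} holds in all of $\mathcal B$. Hence in $Q_{\theta r}(X_0)$ we can raise $a$, or lower $b$, by $c_0d$, where $c_0:=c_1k/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
Choose $\gamma\in(0,\frac12]$ with $1-c_0\le\theta^\gamma$, and let $r_j:=\theta^j\rho$. By Lemma \ref{lem:trap}, $u$ satisfies ${\rm Trap}(-3C_2E,3C_2E,r_0)$. At each scale we apply Lemma \ref{lem:harnack} if \eqref{eq:gap} holds, and keep the same shifts if it does not. Since $A\le1/\rho$, we obtain ${\rm Trap}(a_j,b_j,r_j)$ with gaps $d_j=b_j-a_j$ such that
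\[
d_{j+1}\le\theta^\gamma d_j+L\big(E\theta^j+E^2/r_j\big).
\]
Summing the geometric series gives $d_j\le CE(\theta^{\gamma j}+E/r_j)$.

Given $r$, pick $j$ with $r_{j+1}<r\le r_j$. By \eqref{eq:close}, and since $U$ is $1$-Lipschitz,
\[
|u-U(\psi+a_j)|\le d_j+C(E^2+Er)\qquad\text{in }Q_r(X_0).
\]
As $r\le\rho\le1$, the theorem follows, with $|a|\le3C_2E$.
\end{proof}

\section{Proof of Proposition \ref{prop:enthalpy}}\label{sec:enth}

We assume \eqref{eq:HA}, fix $t\in(0,T_1]$, and write $E=E(t)$ and $\rho=\rho(t)$. For $E\le r\le\rho$ we set
\[
\eta(r):=\Big(\frac r\rho\Big)^\gamma+\Big(\frac Er\Big)^{1/2},\qquad h:=C_3\big(\sqrt{Er}+r^2\big),\qquad C_3:=2M+12C_2 .
\]
Note that
\begin{equation}\label{eq:eta}
\int_E^\rho\eta(r)\frac{\rd r}r\le C,\qquad\frac hr\le C\eta(r),\qquad\vep^2+\frac{\vep^2}h\le CE\Big(\frac Er\Big)^{1/2},\qquad 3C_2E\le\frac h4 .
\end{equation}

\begin{lem}[Time increments]\label{lem:incr}
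If $E\le r\le\rho$ and $|\psi(x,t)|\ge h$, then
\[
|v(x,t)-v(x,t-r^2)|\le CE\,\eta(r).
\]
\end{lem}

\begin{proof}
On the segment $\{x\}\times[t-r^2,t]$ the function $\psi$ keeps its sign, and $|\psi|\ge h/2$.

\smallskip
\emph{First case: $\psi(x,t)<0$.} By \eqref{eq:trap}, Lemma \ref{lem:profiles}(iii) and \eqref{eq:gtails}, on this segment
\[
0\le v=u\le U_+(-h/4)\le C\vep^2+C\vep e^{-ch/\vep}\le C(\vep^2+\vep^2/h).
\]
The claim follows from \eqref{eq:eta}.

\smallskip
\emph{Second case: $\psi(x,t)>0$.} Let $R:=\max\{r,\min\{\psi(x,t),\rho\}\}\in[r,\rho]$. We first show that
\begin{equation}\label{eq:oscR}
\osc_{Q_R(x,t)\cap\{\psi\ge h/2\}}v\le CE\Big[\Big(\frac R\rho\Big)^\gamma+\Big(\frac Er\Big)^{1/2}\Big].
\end{equation}
If $(2M+1)R>\rho$, this follows from $|v|\le CE$. Otherwise $\psi(x,t)\le R\le1/(2M)$. By \eqref{eq:dist}, $Q_R(x,t)\subset Q_{(2M+1)R}(x_0,t)$ for some $x_0\in\Gamma_t$. We apply Theorem \ref{thm:osc} in the larger cylinder. It shows that, where $\psi>0$, the function $v$ equals $U(\psi+a)-\psi$ up to an error allowed by \eqref{eq:oscR}, with $|a|\le h/4$. By \eqref{eq:gtails}, the oscillation of $z\mapsto U(z+a)-z$ on $[h/2,\infty)$ is at most $C\vep e^{-ch/\vep}\le C\vep^2/h$. This proves \eqref{eq:oscR}.

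If $R\le8Mr$, the lemma follows at once from \eqref{eq:oscR}. If $R>8Mr$, then $R\le\psi(x,t)$. In $Q':=Q_{R/(4M)}(x,t)$ we therefore have
\[
\psi\ge\psi(x,t)/2\ge\max\{R,h\}/2 .
\]
By \eqref{eq:trap}, $u\ge cR$ in $Q'$. Hence $|Hv|=|Hu|\le C\vep^2/R^3$ there, by \eqref{eq:F}. Interior estimates for the heat equation and \eqref{eq:oscR} give
\[
\osc_{Q_r(x,t)}v\le C\frac rR\Big(\osc_{Q'}v+\frac{\vep^2}R\Big)\le CE\,\eta(r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:enthalpy}]
Let $P_\tau:=e^{\Le\,\tau\Delta}$. We use the standard bounds
\[
\|\Delta P_\tau w\|_\infty\le C\tau^{-1}\|w\|_\infty,\qquad\|\Delta P_\tau w\|_\infty\le C\tau^{-1/2}\|\nabla w\|_\infty .
\]
Subtracting the equations for $S_\vep$ and $S$ gives $\partial_t\sigma-\Le\,\Delta\sigma=-\ell\Delta(v-\vep S)$ in the sense of distributions. Since $\sigma$, $\nabla v$ and $\nabla S$ are bounded, Duhamel's formula applies:
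\[
\sigma(t)=P_t\sigma(0)+\ell\vep\int_0^t\Delta P_\tau S(t-\tau)\rd\tau-\ell\int_0^t\Delta P_\tau v(t-\tau)\rd\tau .
\]
The first two terms are bounded by $\delta+C\vep\sqrt t\le CE$. We split the last integral into three ranges.

\smallskip
\emph{Step 1: Large scales.} By Lemma \ref{lem:trap}, the range $\tau\ge\rho^2$ contributes at most
\[
CE\int_{\rho^2}^te^{-K\tau}\frac{\rd\tau}\tau\le CE,
\]
because either $\rho^2=t/2$ or $K\rho^2\ge1$.

\smallskip
\emph{Step 2: Small scales.} By Lemma \ref{lem:lip}, the range $\tau\le\min\{E,\rho\}^2$ contributes at most $C\int_0^{E^2}\tau^{-1/2}\rd\tau\le CE$. If $E\ge\rho$, this ends the proof.

\smallskip
\emph{Step 3: Intermediate scales.} For $E^2\le\tau\le\rho^2$, write $v(t-\tau)=v(t)+[v(t-\tau)-v(t)]$. The first part integrates exactly:
\[
\int_{E^2}^{\rho^2}\Delta P_\tau v(t)\rd\tau=\Le^{-1}\big(P_{\rho^2}-P_{E^2}\big)v(t)=O(E).
\]
For the second part put $\tau=r^2$, and consider the strip $\mathcal S:=\{|\psi(\cdot,t)|<h\}$. For every $y\in\RR^N$ we have
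\[
|\mathcal S\cap B_r(y)|\le Chr^{N-1}.
\]
This is trivial if $h\ge1/(2M)$. Otherwise, if the ball meets $\mathcal S$, then $\partial_e\psi\ge1/(4M)$ on the ball for some unit vector $e$, because $r\le1/A_0\le1/(8M^2)$. The bound then follows from Fubini's theorem.

The kernel of $\Delta P_{r^2}$ is bounded by $Cr^{-N-2}e^{-c|y|^2/r^2}$. Summing over a lattice of balls of radius $r$, we see that the integral over $\mathcal S$ of any translate of this bound is at most $Ch/r^3$. We use $|v|\le CE$ on $\mathcal S$ and Lemma \ref{lem:incr} outside it, and obtain
\[
\big\|\Delta P_{r^2}[v(t-r^2)-v(t)]\big\|_\infty\le\frac{CE}{r^2}\Big(\frac hr+\eta(r)\Big)\le\frac{CE}{r^2}\,\eta(r).
\]
Since $\rd\tau=2r\rd r$, this part also contributes at most $CE$, by \eqref{eq:eta}.
\end{proof}

\section{Proof of Proposition \ref{prop:exist}}\label{sec:exist}

This section is independent of the previous ones. The method is standard. We fix the domain by a change of variables in the spirit of \cite{DH}; for the scalar problem see \cite{BaL}.

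Let $\Omega:=\{\psi_0>0\}$, which is uniformly of class $C^{2,\alpha}$. We denote by $\|\cdot\|_{j+\alpha}$ the parabolic H\"older norms over the time interval $[0,T]$, with $T\le1$. We use the following linear result \cite[Chapter IV, Theorem 5.3]{LSU}. Let $\mathbf b\in C^{1,\alpha}$ be uniformly transversal to $\partial\Omega$, and let $\mathcal G(\cdot,0)=0$ on $\partial\Omega$. Then the problem
\begin{equation}\label{eq:linear}
-Hw=\mathcal F\ \text{ in }\Omega,\qquad\mathbf b\cdot\nabla w=\mathcal G\ \text{ on }\partial\Omega,\qquad w(\cdot,0)=0
\end{equation}
has a unique solution of finite $\|\cdot\|_{2+\alpha}$ norm. It satisfies $\|w\|_{2+\alpha}\le C(\|\mathcal F\|_\alpha+\|\mathcal G\|_{1+\alpha})$, with $C$ independent of $T$. In this section constants may depend on the data.

\begin{proof}[Proof of Proposition \ref{prop:exist}]
\emph{Step 1: New unknowns.} With $Z:=S-\ell Y$, the enthalpy equation becomes
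\begin{equation}\label{eq:Z}
\partial_tZ-\Delta Z=-\ell\,\partial_t\psi^+,\qquad Z(\cdot,0)=S_0-\ell\psi_0^+,
\end{equation}
and $Z=S$ on the front. Let $\mathbf n$ be a mollification of $-\nabla\psi_0$ such that $\psi_0-\mathbf n\cdot\nabla\psi_0\ge c$ in $\overline\Omega$. We look for $\psi$ in the form
\begin{equation}\label{eq:hodo}
\psi\big(y+w(y,t)\mathbf n(y),t\big)=\big(1+w(y,t)\big)\psi_0(y).
\end{equation}
Here $w$ is defined for $y\in\overline\Omega$, is small in $C^1$, and is extended to $\RR^N$ by a fixed linear extension operator.

Let $J:=I+D(w\mathbf n)$. Differentiating \eqref{eq:hodo} gives
\[
\nabla\psi=\mathbf p(y,w,\nabla w):=J^{-\top}\nabla\big((1+w)\psi_0\big),\qquad\partial_t\psi=(\psi_0-\mathbf n\cdot\mathbf p)\,\partial_tw .
\]
It also gives $J^\top D^2\psi\,J=(\psi_0-\mathbf n\cdot\mathbf p)D^2w$, up to terms that depend only on $(y,w,\nabla w)$. At $(w,\nabla w)=0$, the derivative of $|\mathbf p|^2$ with respect to $\nabla w$ is the transversal field
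\[
\mathbf b:=2(\psi_0-\mathbf n\cdot\nabla\psi_0)\nabla\psi_0 .
\]
So the first two equations in \eqref{eq:NEF} take the form \eqref{eq:linear}, with
\[
\begin{split}
\mathcal F[w]&={\rm tr}\big[\big((J^\top J)^{-1}-I\big)D^2w\big]+q(y,w,\nabla w),\\
\mathcal G[w]&=e^{Z(y+w\mathbf n,t)}-|\nabla\psi_0|^2+w\,q_0(y,w,\nabla w)+\sum_{i,j}\partial_iw\,\partial_jw\,q_{ij}(y,w,\nabla w).
\end{split}
\]
The functions $q$, $q_0$, $q_{ij}$ are smooth in $(w,\nabla w)$ near $0$. In $y$, the first is $C^\alpha$ and the others are $C^{1,\alpha}$. If $w(\cdot,0)=0$, then $\mathcal G[w](\cdot,0)=0$ on $\partial\Omega$, by the assumption on the data.

\smallskip
\emph{Step 2: Fixed point.} Let $\mathcal K:=\{w:\|w\|_{2+\alpha}\le R,\ w(\cdot,0)=0\}$ and $T':=T^{(1-\alpha)/2}$. For $w\in\mathcal K$, interpolation gives $\|w\|_{1+\alpha}\le CRT'$. If $T$ is small depending on $R$, then \eqref{eq:hodo} defines $\psi$, with $|\partial_t\psi|\le CR$. The solution of \eqref{eq:Z} then satisfies $\|Z\|_{1+\alpha}\le C+CRT'$.

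Every product in $\mathcal F[w]$ and $\mathcal G[w]$ contains a small factor. Indeed,
\[
\|(J^\top J)^{-1}-I\|_\alpha\le C\|w\|_{1+\alpha},\qquad\|\partial_iw\,\partial_jw\|_{1+\alpha}\le C\|w\|_{1+\alpha}\|w\|_{2+\alpha}.
\]
Therefore
\[
\|\mathcal F[w]\|_\alpha+\|\mathcal G[w]\|_{1+\alpha}\le C+C(R)\,T',
\]
where $C$ does not depend on $R$. Choose $R$ large and then $T$ small. Solving \eqref{eq:linear} with the data $\mathcal F[w]$ and $\mathcal G[w]$ then maps $\mathcal K$ into itself.

The set $\mathcal K$ is convex, and compact for locally uniform convergence. If $w_j\to w$ in $\mathcal K$, then the derivatives appearing above converge locally uniformly, and $\partial_t\psi_j^+$ converges weakly-$*$ in $L^\infty$. So the data converge locally uniformly, and by uniqueness for \eqref{eq:linear} so do the solutions. The Schauder--Tychonoff theorem gives a fixed point. The corresponding pair $(\psi,Z+\ell\psi^+)$ satisfies Definition \ref{def:classical}.
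\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:zone}, and of Corollary \ref{cor:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $A:=\max\{A_0,2C_*\}$, $K:=K_0A^2$ and $c:=e_A$. For fixed $\vep$, the semilinear system \eqref{eq:system} has a unique local solution that is continuous in time with values in the bounded uniformly continuous functions. It is smooth for $t>0$, and it can be continued as long as it stays bounded. By the maximum principle, $0\le u\le\sup u(\cdot,0)$. So the solution can be continued as long as $\sigma$ stays bounded.

Since $\|\sigma(\cdot,0)\|_\infty\le\delta<A\delta$, condition \eqref{eq:HA} holds for small $T_1>0$. Whenever it holds, Proposition \ref{prop:enthalpy} improves it to $\|\sigma(\cdot,t)\|_\infty\le\frac A2E(t)$. By continuity, \eqref{eq:HA} holds with $T_1=T$. The bound on $v$ is contained in Lemma \ref{lem:trap}.
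\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zone}]
Constants may now depend on $T$, $t_1$, $R$ and $\vartheta$. We have just seen that \eqref{eq:HA} holds on $[0,T]$. For $t\in[t_1,T]$ we have $E\le C\vep$ and $\rho\ge c$. Set $\alpha:=\gamma/2$.

\smallskip
\emph{Step 1: Proof of (i).} Apply Theorem \ref{thm:osc} at $X_0=(x_0,t)$ with $r=\sqrt\vep$. Let
\[
p:=\nabla\psi(X_0),\qquad b:=a/\vep,\qquad\hat u(y,\tau):=\vep^{-1}u(x_0+\vep y,t+\vep^2\tau).
\]
In $Q_{2R\vep}(X_0)$ we have $\psi=\vep\,p\cdot y+O(\vep^2)$. Hence $w:=\hat u-g(p\cdot y+b)$ satisfies $|w|\le C\vep^\alpha$ in $Q_{2R}(0,0)$.

In $Q_{2R\vep}(X_0)$ we also have $e^{S_\vep}=|p|^2+O(\vep)$, by \eqref{eq:Psi} and Theorem \ref{thm:main}. So \eqref{eq:F} gives $H\hat u=\frac12|p|^2\beta(\hat u)+O(\vep)$. The function $g(p\cdot y+b)$ solves this equation without the error term, and $\beta$ is Lipschitz. Therefore $|Hw|\le C\vep^\alpha$, and interior estimates give (i).

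\smallskip
\emph{Step 2: Proof of (ii).} By \eqref{eq:trap} there is $R_1\ge1$ such that $u<\vartheta\vep$ where $\psi\le-R_1\vep$, and $u>\vartheta\vep$ where $\psi\ge R_1\vep$. Let $\nu:=\nabla\psi/|\nabla\psi|$. For small $\vep$ the normal segments
\[
\{x_0+s\nu(x_0):|s|\le2MR_1\vep\},\qquad x_0\in\Gamma_t,
\]
are disjoint and cover $\{|\psi(\cdot,t)|<R_1\vep\}$. Their endpoints lie on opposite sides of this strip. By (i) with $R=2MR_1+2$, the function $u$ is strictly increasing along each segment. So the level set is a normal graph of height at most $C\vep$.

Since $g'\ge c$ on bounded sets, (i) also shows that $\nu_\vep:=\nabla u/|\nabla u|$ satisfies
\[
\|\nu_\vep(x_0+\vep\,\cdot\,)-\nu(x_0)\|_{C^{1/2}(B_R)}\le C\vep^\alpha .
\]
Let $x,x'$ be points of the level set. If $|x-x'|\le\vep$, then
\[
|\nu_\vep(x)-\nu_\vep(x')|\le C\vep^\alpha(|x-x'|/\vep)^{1/2}\le C|x-x'|^\alpha .
\]
If $|x-x'|\ge\vep$, we use that $\nu$ is Lipschitz on $\Gamma_t$. This gives the bound $C\vep^\alpha+C\min\{|x-x'|,1\}\le C|x-x'|^\alpha$.
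\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The data $(U(\psi_0),S_0)$ are $\vep$-prepared. The data $(\psi_0^+,S_0)$ are $\delta$-prepared with $\delta=C\vep|\log\vep|$. Indeed, by \eqref{eq:gtails},
\[
z^+\le U(z+C\vep),\qquad U(z-\delta)\le z^++U(-\delta)\le z^++\vep^2 .
\]
Both rates now follow from Theorem \ref{thm:main}. Finally, $\omega_\vep=HY_\vep$ converges in the sense of distributions to $H(\psi^+)=|\nabla\psi|\,\mathcal H^{N-1}|_{\Gamma_t}\rd t$, and $|\nabla\psi|=e^{S/2}$ on $\Gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} J. Andersson, G. S. Weiss, \emph{A parabolic free boundary problem with Bernoulli type condition on the free boundary}, J. Reine Angew. Math. 627 (2009).

\bibitem{AS} A. Audrito, J. Serra, \emph{Interface regularity for semilinear one-phase problems}, Adv. Math. 403 (2022).

\bibitem{BaL} O. Baconneau, A. Lunardi, \emph{Smooth solutions to a class of free boundary parabolic problems}, Trans. Amer. Math. Soc. 356 (2004).

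\bibitem{BCN} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in: Analysis and Partial Differential Equations, Dekker, 1990.

\bibitem{BNS} H. Berestycki, B. Nicolaenko, B. Scheurer, \emph{Traveling wave solutions to combustion models and their singular limits}, SIAM J. Math. Anal. 16 (1985).

\bibitem{BC} A. Bertozzi, P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. 152 (1993).

\bibitem{BrL} C.-M. Brauner, A. Lunardi, \emph{Instabilities in a two-dimensional combustion model with free boundary}, Arch. Ration. Mech. Anal. 154 (2000).

\bibitem{BuL} J. Buckmaster, G. Ludford, \emph{Theory of Laminar Flames}, Cambridge University Press, 1982.

\bibitem{CLW} L. Caffarelli, C. Lederman, N. Wolanski, \emph{Uniform estimates and limits for a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997).

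\bibitem{CV} L. Caffarelli, J. L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{CMST} E. Casey, C. Mihaila, M. Soria-Carro, C. Torres-Latorre, \emph{A fully nonlinear parabolic segregation problem}, arXiv:2610.38480.

\bibitem{DH} P. Daskalopoulos, R. Hamilton, \emph{Regularity of the free boundary for the porous medium equation}, J. Amer. Math. Soc. 11 (1998).

\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem{DFS} D. De Silva, N. Forcillo, O. Savin, \emph{Perturbative estimates for the one-phase Stefan problem}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{DM} A. Ducrot, M. Marion, \emph{Two-dimensional travelling wave solutions of a system modelling near equi-diffusional flames}, Nonlinear Anal. 61 (2005).

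\bibitem{FW} J. Fern\'andez Bonder, N. Wolanski, \emph{A free-boundary problem in combustion theory}, Interfaces Free Bound. 2 (2000).

\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{Kim} I. Kim, \emph{A free boundary problem arising in flame propagation}, J. Differential Equations 191 (2003).

\bibitem{LSU} O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LRW} C. Lederman, J.-M. Roquejoffre, N. Wolanski, \emph{Mathematical justification of a nonlinear integro-differential equation for the propagation of spherical flames}, Ann. Mat. Pura Appl. 183 (2004).

\bibitem{LVW} C. Lederman, J. L. V\'azquez, N. Wolanski, \emph{Uniqueness of solution to a free boundary problem from combustion}, Trans. Amer. Math. Soc. 353 (2001).

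\bibitem{Lo} L. Lorenzi, \emph{A free boundary problem stemmed from combustion theory. Part I: Existence, uniqueness and regularity results}, J. Math. Anal. Appl. 274 (2002).

\bibitem{MS} B. Matkowsky, G. Sivashinsky, \emph{An asymptotic derivation of two models in flame theory associated with the constant density approximation}, SIAM J. Appl. Math. 37 (1979).

\bibitem{Sa} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).

\bibitem{Si} G. Sivashinsky, \emph{Nonlinear analysis of hydrodynamic instability in laminar flames. I. Derivation of basic equations}, Acta Astronaut. 4 (1977).

\bibitem{We} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003).

\end{thebibliography}

\end{document}
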